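\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sphere}{\mathbb{S}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Area}{Area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Hofer Growth and Autonomous Flows in Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a surface of finite genus and finite area, closed or open, we show that the Hofer norm of an autonomous Hamiltonian flow either grows linearly or never exceeds the area of the surface. The level sets of the Hamiltonian decide which case occurs, and the bound is optimal on every such surface other than the sphere. This extends to all genera the dichotomy of Buhovsky, Feuerstein, Polterovich and Shelukhin for the sphere, and lowers their constant from $19$ to $1$.
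\end{abstract}

\tableofcontents

\section{Introduction}

Let $(\Sigma,\omega)$ be a connected symplectic surface without boundary, of finite genus and finite area. It may be closed or open; compact surfaces with boundary are included through their interiors. We scale $\omega$ so that $\Area(\Sigma)=1$. A compactly supported smooth function $K$ on $[0,1]\times\Sigma$ defines a vector field by $\omega(X_{K_t},\cdot)=-dK_t$, whose flow we denote by $\phi^t_K$. The maps $\phi^1_K$ form the group $\Ham_c(\Sigma)$. Writing $\osc=\max-\min$, the Hofer norm and distance \cite{Hof,LM1} are
\[
\norm{\varphi}:=\inf_{\phi^1_K=\varphi}\int_0^1\osc K_t\,dt,\qquad d(\varphi,\psi):=\norm{\varphi\psi^{-1}}.
\]
The distance $d$ is bi-invariant, and autonomous (time-independent) Hamiltonians $H,F\in C^\infty_c(\Sigma)$ satisfy
\begin{equation}\label{eq:lip}
d(\phi^t_H,\phi^t_F)\leq\abs{t}\osc(H-F).
\end{equation}
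For autonomous $H$ the function $t\mapsto\norm{\phi^t_H}$ is even and subadditive, so it has a growth rate
\[
\rho(H):=\lim_{t\to+\infty}\frac{\norm{\phi^t_H}}{t}=\inf_{t>0}\frac{\norm{\phi^t_H}}{t}.
\]
The flow is said to grow linearly if $\rho(H)>0$. A question of Polterovich, recorded as \cite[Question 1.1]{BFPS}, asks whether there are flows of intermediate growth, that is, unbounded flows with $\rho(H)=0$.

Polterovich and Siburg \cite{PSi} showed that there are none on open surfaces of infinite area. In finite area, a non-contractible regular level circle forces linear growth \cite{LM2,Pol}, and this accounts for generic Hamiltonians on closed surfaces of positive genus; see also \cite[Section 6.3]{PR}. The question was answered for the sphere by Buhovsky, Feuerstein, Polterovich and Shelukhin \cite[Theorem 1.2]{BFPS}. They proved an \emph{enhanced} dichotomy: a flow on $\sphere^2$ with $\rho(H)=0$ is bounded by $19\Area(\sphere^2)$, whatever $H$ is. They left open the case of other surfaces, where they expected a dichotomy but not necessarily an enhanced one, as well as the problem of the best constant. Our goal is to prove the enhanced dichotomy on every $\Sigma$ as above, with a constant which does not depend on the topology.

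\subsection{Level circles of an autonomous Hamiltonian}

Let $H\in C^\infty_c(\Sigma)$. We call $c\in\R$ \emph{admissible} if it is a regular value of $H$ and, in case $\Sigma=\sphere^2$, no component of $H^{-1}(c)$ bisects the area. Two disjoint circles cannot both bisect the sphere, so the second condition excludes at most one value. Admissible values therefore form an open set of full measure. If $\Sigma$ is open then $0$ is a critical value, so admissible levels are always compact. We call their components the \emph{regular circles} of $H$.

A contractible regular circle $\gamma$ bounds a closed disc $D_\gamma$. This disc is unique unless $\Sigma=\sphere^2$, in which case we take the smaller one. We write $\abs{D}$ for the area of a disc $D$. We set $\epsilon(\gamma)=1$ if $H$ increases as one enters $D_\gamma$, and $\epsilon(\gamma)=-1$ otherwise.

\begin{defn}\label{defn:profile}
Assume that all regular circles of $H$ are contractible. The profile of $H$ is the function $s_H:(0,\infty)\to\R$ given by
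\[
s_H(x):=\int_\R n_x(c)\,dc,\qquad n_x(c):=\sum_{\gamma\subset H^{-1}(c),\ \abs{D_\gamma}>x}\epsilon(\gamma).
\]
We also put $a(H):=\sup_\gamma\abs{D_\gamma}$, with $a(H)=0$ if $H$ is constant.
\end{defn}

The integral converges by Lemma \ref{lem:count}. On the sphere the profile is, up to normalisation, the symmetrisation introduced in \cite{BFPS}. The same signed count, without the condition on the area, appears in the formula of Gambaudo and Ghys for the Ruelle invariant \cite{GG}.

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $H\in C^\infty_c(\Sigma)$.
\begin{itemize}
\item[i)] If all regular circles of $H$ are contractible and $s_H\equiv0$, then
\[
\norm{\phi^t_H}\leq\min\{\Area(\Sigma),\,2a(H)\}\qquad\text{for all }t\in\R.
\]
\item[ii)] In every other case $\rho(H)>0$.
\end{itemize}
\end{thm}

In particular, an autonomous flow whose norm exceeds $\Area(\Sigma)$ at a single time grows linearly. Together with \cite{PSi}, the theorem rules out intermediate growth on every surface of finite genus. The constant is the best possible:

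\begin{prp}\label{prp:sharp}
If $\Sigma\neq\sphere^2$, then for every $\varepsilon>0$ there is $H\in C_c^\infty(\Sigma)$ with $\rho(H)=0$ and $\norm{\phi^1_H}>\Area(\Sigma)-\varepsilon$.
\end{prp}

\begin{rem}
In \cite{BFPS} lengths are measured with the uniform norm of mean-zero Hamiltonians, which is at most the oscillation. Theorem \ref{thm:main} thus replaces $19$ by $1$ in their convention too. We do not know whether $1$ is optimal on the sphere.
\end{rem}

Part ii) comes from explicit estimates. From now on $g$ denotes the genus of $\Sigma$, except that we set $g=1$ when $\Sigma$ is open and planar. Thus $g=0$ only for the sphere. For an integer $k\geq1$ with $k+2g\geq2$, and for $\lambda\in[\frac1{k+1},\frac1k)$, define
\begin{equation}\label{eq:parameters}
\eta:=\frac{(k+1)\lambda-1}{2(k+2g-1)},\qquad x_j:=\lambda+(j-1)(\lambda-2\eta),\quad j=1,\dots,k.
\end{equation}

\begin{thm}\label{thm:lower}
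If all regular circles of $H$ are contractible, then for all $k$ and $\lambda$ as above
\[
\rho(H)\geq\frac1{k+g}\,\abs[\Big]{\sum_{j=1}^ks_H(x_j)}.
\]
\end{thm}

The idea behind this estimate is due to Morabito and Trifa \cite{MoT}, who built on \cite{Mor,MT} to bound the Hofer energy of braids. They use Lagrangian links with exactly $g$ non-contractible components, close up the surface by gluing discs, and compensate for the area of the region carrying the genus by the parameter $\eta$ of \eqref{eq:parameters}. A difference of two link spectral invariants then isolates the quantity of interest. Such links suit our problem because $H$ may be supported in a single disc which fills almost all of $\Sigma$: there is then room for $g$ circles outside the support, but almost no area for further complementary regions. For $g=0$ the estimate is known \cite{BFPS}, and rests on \cite{PS,CGHMSS}.

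\begin{rem}
The factor $\frac1{k+g}$ is the reason for assuming finite genus. Surfaces with infinite genus and finite area are not covered by this paper.
\end{rem}

Part i) uses no Floer theory. As in \cite{BFPS}, we compare $H$ with a rotationally symmetric Hamiltonian by a variant of Sikorav's trick \cite{Sik}. The new point is that all the discs $D_\gamma$, of all sizes, can be moved into place by a single flow, and that the Hofer length of this flow is paid only twice. The argument needs no bound on the derivatives of $H$, so it also applies to continuous Hamiltonians. By \eqref{eq:lip}, a compactly supported continuous function $H$ defines a one-parameter subgroup $\phi^t_H$ of the Hofer completion of $\Ham_c(\Sigma)$, and $\rho(H)$ still makes sense.

\begin{thm}\label{thm:continuous}
Let $H$ be continuous and compactly supported. Then either $\rho(H)>0$, or $\norm{\phi^t_H}\leq\Area(\Sigma)$ for all $t$.
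\end{thm}

On the sphere, the dichotomy of \cite{BFPS} is stated for Hamiltonians of class $C^2$.

\subsection{Structure of the paper}

In Section \ref{sec:links} we recall the properties of link spectral invariants and bound the growth of radial Hamiltonians from below. In Section \ref{sec:profile} we approximate a Hamiltonian, together with its profile, by step functions. Section \ref{sec:proof} compares step functions with radial Hamiltonians and proves Theorems \ref{thm:lower} and \ref{thm:main}. Proposition \ref{prp:sharp} is proved in Section \ref{sec:sharp}, and Theorem \ref{thm:continuous} in Section \ref{sec:continuous}.

\section{Link spectral invariants and a double cover}\label{sec:links}

A link $\underline L=L_1\cup\dots\cup L_n$ on a closed connected symplectic surface $X$ is a union of disjoint embedded circles. Given $\eta\geq0$, it is called \emph{$\eta$-monotone} if the closure of each component $B$ of $X\setminus\underline L$ is planar, and the number
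\begin{equation}\label{eq:monotone}
\Area(B)+2\eta(n_B-1)
\end{equation}
does not depend on $B$. Here $n_B$ is the number of boundary circles of $B$.

\begin{thm}[{\cite[Theorem 1.13]{CGHMSS}}]\label{thm:CGHMSS}
An $\eta$-monotone link $\underline L$ with $n$ components determines a function $c_{\underline L}:C^\infty([0,1]\times X)\to\R$ with the following properties.
\begin{itemize}
\item (Hofer Lipschitz) $\int_0^1\min(K_t-K'_t)\,dt\leq c_{\underline L}(K)-c_{\underline L}(K')\leq\int_0^1\max(K_t-K'_t)\,dt$.
\item (Lagrangian control) If $K_t|_{L_i}=h_i(t)$ for all $i$, then $c_{\underline L}(K)=\frac1n\sum_i\int_0^1h_i(t)\,dt$.
\item (Homotopy invariance) For mean-normalised $K$, the value $c_{\underline L}(K)$ depends only on the homotopy class of the path $(\phi^t_K)_{t\in[0,1]}$ with fixed endpoints.
\item (Shift) $c_{\underline L}(K+h(t))=c_{\underline L}(K)+\int_0^1h(t)\,dt$.
\end{itemize}
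\end{thm}

Let $\underline L$ and $\underline L'$ be two such links, possibly with different $n$ and $\eta$. For any $K$, normalised or not, the difference $c_{\underline L}(K)-c_{\underline L'}(K)$ depends only on the homotopy class of the path. Since both terms lie between $\int\min K_t\,dt$ and $\int\max K_t\,dt$, we have
\begin{equation}\label{eq:difference}
\abs{c_{\underline L}(K)-c_{\underline L'}(K)}\leq\int_0^1\osc K_t\,dt.
\end{equation}
We also recall that $\pi_1(\Ham(X))$ is trivial in positive genus and has order two for the sphere \cite[Section 7.2]{Pol}.

Let $\D(b):=\{z\in\C\mid\pi\abs z^2\leq b\}$. We use three standard consequences of Moser's argument and isotopy extension, valid on any connected symplectic surface.
\begin{itemize}
\item[(D1)] $\D(b)$ embeds symplectically whenever $b$ is less than the total area.
\item[(D2)] Every smooth closed disc of area $b$ is the image of such an embedding.
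\item[(D3)] Two symplectic embeddings of $\D(b_1)\sqcup\dots\sqcup\D(b_m)$ differ by a compactly supported Hamiltonian diffeomorphism.
\end{itemize}

\subsection{Proof of monotonicity}

Let $X$ be closed, of genus $g$ and area $1$, and let $k,\lambda,\eta,x_j$ be as in \eqref{eq:parameters}. From $k\lambda<1\leq(k+1)\lambda$ we get
\begin{equation}\label{eq:eta}
0\leq2\eta<\frac{\lambda}{k+2g-1},\qquad 1-x_k=1-k\lambda+2\eta(k-1)=\lambda-4g\eta.
\end{equation}
In particular $0<x_1<\dots<x_k<1$. Fix a symplectic embedding $u:\D(b)\to X$ with $x_k<b<1$, and put $L_j:=u(\partial\D(x_j))$. Outside the image of $u$ choose disjoint circles $\alpha_1,\dots,\alpha_g$ whose union $\underline\alpha$ does not separate $X$. Set
\[
\underline L:=L_1\cup\dots\cup L_k\cup\underline\alpha.
\]
This is a nested version of the links in \cite[Section 2.1]{MoT}. For $g\geq1$ the closure of its outer region is not planar. That closure has only one boundary circle, so the extension in \cite[Remark 2.5]{MoT} does not apply either. We therefore pass to a cover.

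Assume $g\geq1$. Cutting $X$ along $\underline\alpha$ gives a compact planar surface $P$ with boundary circles $\alpha_1^\pm,\dots,\alpha_g^\pm$. Take two copies of $P$, and glue $\alpha_i^+$ in each copy to $\alpha_i^-$ in the other. The result is a connected double cover $\pi:\widetilde X\to X$, which we equip with the pulled-back area form.

\begin{lem}\label{lem:monotone}
If $g=0$, the link $\underline L$ is $\eta$-monotone. If $g\geq1$, the link $\pi^{-1}(\underline L)$ is $\eta$-monotone and the link $\pi^{-1}(\underline\alpha)$ is $0$-monotone.
\end{lem}

\begin{proof}
Let $g\geq1$. No two boundary circles of the same copy of $P$ are identified, so both copies are embedded in $\widetilde X$. They are planar and have equal areas, which proves the claim about $\pi^{-1}(\underline\alpha)$. The lifts of the $L_j$ divide each copy into a disc of area $\lambda$, then $k-1$ annuli of area $\lambda-2\eta$, and finally a planar region with $2g+1$ boundary circles. By \eqref{eq:eta} the last region has area $\lambda-4g\eta$. In each case \eqref{eq:monotone} equals $\lambda$. For $g=0$ the same count applies to $X$ itself.
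\end{proof}

\subsection{The estimate for radial Hamiltonians}

Let $r:[0,\infty)\to\R$ be smooth and vanish on $[b,\infty)$ for some $b<1$. Given a symplectic embedding $u:\D(b)\to\Sigma$, define the \emph{radial Hamiltonian} $H_r$ by $H_r(u(z))=r(\pi\abs z^2)$, extended by zero. By (D3), the conjugacy class of its flow does not depend on $b$ or $u$. Neither, therefore, does $\norm{\phi^t_{H_r}}$.

\begin{prp}\label{prp:radial}
Let $r$ be as above, and assume that $r(\frac12)=0$ if $\Sigma=\sphere^2$. Then
\[
\rho(H_r)\geq\frac1{k+g}\,\abs[\Big]{\sum_{j=1}^kr(x_j)}.
\]
\end{prp}

\begin{proof}
We may take $b>x_k$. Fix $T>0$ and a Hamiltonian $K$ with $\phi^1_K=\phi^T_{H_r}$. If $\Sigma$ is closed, put $X=\Sigma$. If it is open, choose a compact connected subsurface whose interior contains $u(\D(b))$ and the supports of all the $K_t$. This subsurface has area less than $1$ and genus at most $g$. Gluing discs to its boundary, and adding handles inside them if needed, we obtain a closed surface $X$ of genus $g$ and area $1$. We extend $K$ and $H_r$ to $X$ by zero.

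For a Hamiltonian $G$ on $X$ define
\[
\xi(G):=\begin{cases}
c_{\pi^{-1}(\underline L)}(G\circ\pi)-c_{\pi^{-1}(\underline\alpha)}(G\circ\pi)&\text{if }g\geq1,\\
c_{\underline L}(G)-c_{u(\partial\D(1/2))}(G)&\text{if }g=0.
\end{cases}
\]
This makes sense by Lemma \ref{lem:monotone}; for $g=0$ note that $b>x_k=1-\lambda>\frac12$, and that an equator is $0$-monotone. A homotopy of Hamiltonian paths with fixed endpoints lifts to such a homotopy on $\widetilde X$. Hence $\xi(G)$ depends only on the homotopy class of $(\phi^t_G)$. By \eqref{eq:difference} we have $\abs{\xi(G)}\leq\int\osc G_t\,dt$. Since $H_r$ equals $r(x_j)$ on $L_j$ and vanishes on $\underline\alpha$, Lagrangian control gives
\[
\xi(2TH_r)=\frac{2T}{k+g}\sum_{j=1}^kr(x_j).
\]
In the universal cover of $\Ham(X)$, the classes defined by $K$ and $TH_r$ differ by a central element of order at most two, so their squares agree. Thus the path obtained by running $K$ twice is homotopic to the flow of $2TH_r$, and
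\[
\abs{\xi(2TH_r)}\leq2\int_0^1\osc K_t\,dt.
\]
Take the infimum over $K$ and divide by $2T$.
\end{proof}

\subsection{Non-contractible circles}

Let $\overline H$ denote the mean of $H$ if $\Sigma$ is closed, and $0$ if $\Sigma$ is open. The next estimate is classical.

\begin{lem}\label{lem:essential}
If $H\in C_c^\infty(\Sigma)$ equals a constant $c$ on a non-contractible embedded circle $\gamma$, then $\rho(H)\geq\abs{c-\overline H}$.
\end{lem}

\begin{proof}
On a closed surface, the inequality $\norm{\phi^T_H}\geq T\abs{c-\overline H}$ is proved in \cite[Sections 7.1 and 7.2]{Pol}. Let $\Sigma$ be open and let $K$ generate $\phi^T_H$. Choose a compact connected subsurface containing $\gamma$ and the supports of $H$ and $K$ in its interior, and glue a one-holed torus to each of its boundary circles. A disc bounded by $\gamma$ in the resulting closed surface could contain none of these tori, so it would lie in $\Sigma$. Hence $\gamma$ remains non-contractible, and the closed case applies. As the areas of the tori tend to infinity the mean of $H$ tends to $0$, and we obtain $\int\osc K_t\,dt\geq T\abs c$.
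\end{proof}

\section{The profile of a Hamiltonian}\label{sec:profile}

In this section all regular circles of $H$ are assumed contractible.

\subsection{The definition}

A family of smooth closed discs is \emph{laminar} if, for any two distinct members, either they are disjoint or one lies in the interior of the other. Two discs with disjoint boundaries can violate this only if they cover $\Sigma$, which is then a sphere. On the sphere our discs have area less than $\frac12$. So in all cases the discs $D_\gamma$ form a laminar family.

\begin{lem}\label{lem:count}
For every admissible $c$ and every $x>0$ we have $\abs{n_x(c)}\leq1/x$.
\end{lem}

\begin{proof}
Order the discs $D_\gamma$ with $\gamma\subset H^{-1}(c)$ by inclusion. They form a finite forest. The interior of a disc minus the union of its children is connected, and $H-c$ does not vanish there. Hence a disc and each of its children have opposite signs.

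The discs of area greater than $x$ form a subforest, closed under passing to parents. Its minimal elements are disjoint, so there are at most $1/x$ of them. The subforest can be partitioned into as many chains as it has minimal elements, with consecutive members of each chain being child and parent. Signs alternate along each chain, so each contributes $0$ or $\pm1$ to $n_x(c)$.
\end{proof}

The preimage of a compact interval of admissible values is a finite union of annuli foliated by regular circles. Along each annulus $\epsilon(\gamma)$ is constant, and $\abs{D_\gamma}$ is a continuous, strictly monotone function of the level. In particular $n_x$ is measurable. It is bounded and vanishes outside the range of $H$, so $s_H$ is well defined, and
\[
\sigma_H(x):=\sup_{y\geq x}\abs{s_H(y)}
\]
is finite for $x>0$. Note that $s_H$ vanishes on $[1,\infty)$, and on $[\frac12,\infty)$ if $\Sigma=\sphere^2$.

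\subsection{Approximation by step functions}

A \emph{step function} is a finite laminar family $\mathcal D$ of discs in $\Sigma$, together with real weights $(w_D)_{D\in\mathcal D}$. We associate with it the functions
\[
S:=\sum_{D\in\mathcal D}w_D\mathbf 1_D\quad\text{on }\Sigma,\qquad s_S(x):=\sum_{\abs D>x}w_D\quad\text{on }[0,\infty).
\]

\begin{lem}\label{lem:approx}
For all $\delta,x_0>0$ there are a constant $h\in\R$ and a step function $S$, whose discs are of the form $D_\gamma$, such that
\[
\abs{w_D}\leq\delta\ \text{ for all }D,\qquad\sup_\Sigma\abs{H-h-S}\leq\delta,\qquad\sup_{x\geq x_0}\abs{s_S(x)-s_H(x)}\leq\delta.
\]
\end{lem}

\begin{proof}
Put $\delta_1:=\frac\delta2\min\{1,x_0\}$. Choose finitely many disjoint compact intervals of admissible values in $[\min H,\max H]$ which cover this range up to measure $\delta_1$. Let $N$ be the total number of annuli in their preimages. Subdivide the intervals into pieces with midpoints $c_i$ and lengths $w_i\leq\delta_2:=\delta/(2N+2)$. Let $\mathcal D$ consist of the discs $D_\gamma$ with $\gamma\subset H^{-1}(c_i)$ for some $i$, and give such a disc the weight $\epsilon(\gamma)w_i$.

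The functions $\mathbf 1_{\{H>c_i\}}$ and $\sum_{\gamma\subset H^{-1}(c_i)}\epsilon(\gamma)\mathbf 1_{D_\gamma}$ are locally constant off $H^{-1}(c_i)$, and have the same jump across each of its components. As $\Sigma$ is connected, they differ by a constant off this level. Away from the chosen levels, $S$ thus differs by a constant from $\sum_iw_i\mathbf 1_{\{H>c_i\}}$, which is within $\delta_1+\delta_2\leq\delta$ of $H-\min H$. On the boundary of a disc, $S$ equals its limit from inside. So the second estimate holds everywhere.

For the third, fix $x\geq x_0$. By Lemma \ref{lem:count}, the levels outside our intervals contribute at most $\delta_1/x_0\leq\delta/2$ to $s_H(x)$. The number $s_S(x)=\sum_iw_in_x(c_i)$ is a Riemann sum for the rest of the integral. Each annulus contributes to $n_x$, up to sign, the indicator function of an initial or final segment of its interval of levels. The error of the Riemann sum is therefore at most $N\delta_2\leq\delta/2$.
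\end{proof}

The lemma says nothing about the profile near $x=0$. Small discs will instead be controlled by
\[
m_H(x):=\sup\bigl\{\abs{H(p)-H(\gamma)}\ \big|\ \gamma\text{ a regular circle},\ \abs{D_\gamma}\leq x,\ p\in D_\gamma\bigr\},
\]
where the supremum of the empty set is $0$.

\begin{lem}\label{lem:small}
We have $m_H(x)\to0$ as $x\to0$. The convergence is uniform over any equicontinuous family of Hamiltonians supported in a fixed compact set $Z$.
\end{lem}

\begin{proof}
Fix a complete Riemannian metric and $\delta>0$. Choose a radius such that, on each ball of this radius centred in $Z$, every $H$ in the family has oscillation at most $\delta$. The areas of these balls are bounded below by some $v>0$. Let $\abs{D_\gamma}<v$ and $p\in D_\gamma$.

If $p\in Z$, the ball centred at $p$ is not contained in $D_\gamma$. It therefore meets $\gamma$, and $\abs{H(p)-H(\gamma)}\leq\delta$. If $p\notin Z$, join $p$ to $\gamma\subset Z$ by a path in $D_\gamma$. The first point $p'$ of the path in $Z$ satisfies $H(p')=0=H(p)$, and the previous case applies to $p'$.
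\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Sketch of the proof for two discs}

Suppose that $H$ consists of a bump on a disc of area $a$, and of the opposite bump on a disjoint disc of the same area. One disc can be carried onto the other by a map $\theta$ of norm close to $a$. Then $\phi^t_H$ is the commutator of $\theta$ with the flow of one bump, so its norm is at most $2\norm\theta$ for all $t$.

For a general $H$ with zero profile the cancellation involves arbitrarily many discs, nested in different ways, and we cannot afford one commutator for each. We shall line the discs up in a rectangle of height close to $1$, so that every move is a horizontal translation by at most about $a$. The following observation lets us pay for all the moves at once.

\begin{lem}\label{lem:word}
Let $(\theta^s)$ be a one-parameter subgroup of $\Ham_c(\Sigma)$ with $\norm{\theta^s}\leq C\abs s$, and let $f_1,\dots,f_n\in\Ham_c(\Sigma)$. If $0\leq s_1\leq\dots\leq s_l\geq\dots\geq s_n\geq0$, then
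\[
d\bigl((\theta^{s_1}f_1\theta^{-s_1})\cdots(\theta^{s_n}f_n\theta^{-s_n}),\ f_1\cdots f_n\bigr)\leq2Cs_l.
\]
\end{lem}

\begin{proof}
The first product equals $\theta^{s_1}f_1\theta^{s_2-s_1}f_2\cdots\theta^{s_n-s_{n-1}}f_n\theta^{-s_n}$. By bi-invariance, deleting a factor $\theta^s$ from a word moves it by $\norm{\theta^s}$. The total variation of the sequence $0,s_1,\dots,s_n,0$ is $2s_l$.
\end{proof}

\subsection{Sliding discs along a rectangle}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For a step function $S$ and $\tau>0$ put
\[
r_\tau(x):=\sum_{D\in\mathcal D}w_D\,\chi\Bigl(\frac{x-\abs D}{\tau}\Bigr),\qquad x\geq0.
\]
For each fixed $x$ we have $r_\tau(x)=s_S(x)$ once $\tau$ is small. For small $\tau$ we also have $\osc r_\tau\leq\osc s_S$, since $r_\tau$ then interpolates between consecutive values of $s_S$.

\begin{prp}\label{prp:slide}
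Let $S$ be a step function with $\abs D\leq a$ and $\abs{w_D}\leq\delta$ for all $D\in\mathcal D$, and let $a'>a$. For every sufficiently small $\tau$ there are $F\in C^\infty_c(\Sigma)$ and a choice of the embedding defining $H_{r_\tau}$ such that
\[
\sup_\Sigma\abs{F-S}\leq\delta\qquad\text{and}\qquad d(\phi^t_F,\phi^t_{H_{r_\tau}})\leq2a'\quad\text{for all }t\in\R.
\]
\end{prp}

\begin{proof}
We may assume that $\mathcal D$ is not empty. Let $U_1,\dots,U_m$ be its maximal discs, numbered so that their areas satisfy $a_1\geq\dots\geq a_m$. They are disjoint, so $\sum a_i<1$. For $\varepsilon>0$ put
\[
q_1:=0,\qquad q_{i+1}:=q_i+a_i+\varepsilon,\qquad\ell:=q_m+a_m,
\]
and consider in $(\R^2,dy_1\wedge dy_2)$ the rectangles
\begin{align*}
\Pi_0&:=[-\varepsilon,\ell+\varepsilon]\times[-\tfrac12-\varepsilon,\tfrac12+\varepsilon],\\
\Pi&:=[-2\varepsilon,\ell+2\varepsilon]\times[-\tfrac12-2\varepsilon,\tfrac12+2\varepsilon].
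\end{align*}
Fix $\varepsilon$ so small that $\Area(\Pi)<1$ and $(1+4\varepsilon)(a_1+\varepsilon)\leq a'$. For $E\subset\R^2$ and $p\in\R$, we write $E+p$ for the translate of $E$ by $(p,0)$.

\medskip
\noindent\textbf{Step 1}: a normal form for $\mathcal D$.

\smallskip
\noindent Choose intervals $I_D=[p_D,p_D+\abs D]$, with $p_{U_i}=q_i$, such that disjoint discs have disjoint intervals, and such that $I_D$ lies in the interior of $I_{D'}$ whenever $D\subsetneq D'$. This can be done from the maximal discs inwards, because the children of a disc $D'$ have total area less than $\abs{D'}$.

Let $\mathcal A$ be the finite set of areas of the discs in $\mathcal D$. For $\beta\in\mathcal A$ and $\kappa>0$, the rectangle
\[
E_\beta:=\Bigl[-\kappa\beta,\ \frac{\beta}{1+\kappa\beta}-\kappa\beta\Bigr]\times\Bigl[-\frac{1+\kappa\beta}2,\ \frac{1+\kappa\beta}2\Bigr]
\]
has area $\beta$, and tends to $[0,\beta]\times[-\frac12,\frac12]$ as $\kappa\to0$. As $\beta$ increases, its height strictly increases and its left side moves strictly to the left. For small $\kappa$ we therefore have:
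\begin{itemize}
\item[(a)] $E_\beta$ lies in the interior of $E_{\beta'}$ whenever $\beta<\beta'$;
\item[(b)] the sets $E_{\abs D}+p_D$ lie in the interior of $\Pi_0$, and two of them are disjoint, or one lies in the interior of the other, exactly when this holds for the corresponding discs of $\mathcal D$.
\end{itemize}
These finitely many conditions are open among convex sets. We may thus replace each $E_\beta$ by a nearby smooth convex disc of the same area, keeping (a), (b) and the notation.

Two finite laminar families with the same inclusions and the same areas differ by a compactly supported Hamiltonian diffeomorphism. To see this, apply (D2) and (D3) to the maximal discs, then to the children inside each of them, and so on. Since $\Area(\Pi)<1$, the rectangle $\Pi$ embeds symplectically in $\Sigma$. By (b) we can choose the embedding so that, viewing $\Pi$ as a subset of $\Sigma$,
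\[
D=E_{\abs D}+p_D\qquad\text{for all }D\in\mathcal D.
\]
In the same way, (a) gives a symplectomorphism $e:\D(a_1)\to E_{a_1}$ with $e(\D(\beta))=E_\beta$ for all $\beta\in\mathcal A$.

Multiply $-y_2$ by a cut-off function with values in $[0,1]$, equal to $1$ near $\Pi_0$ and supported in the interior of $\Pi$. Let $\theta^s$ be the flow of the product. Then $\norm{\theta^s}\leq(1+4\varepsilon)\abs s$. Since $\Pi_0$ is convex, $\theta^s(y)=y+(s,0)$ whenever $y$ and $y+(s,0)$ both lie in $\Pi_0$.

\medskip
\noindent\textbf{Step 2}: the Hamiltonians.

\smallskip
\noindent For $\beta\in\mathcal A$ define $P_\beta$ on $\R^2$ by $P_\beta(e(z)):=\chi((\pi\abs z^2-\beta)/\tau)$, extended by zero. It is supported in $E_\beta$, and equals $1$ on $E_\beta$ outside a collar of the boundary of area $\tau$. For a function $Q$ on $\R^2$ write $Q^{[p]}(y):=Q(y_1-p,y_2)$. All the translates used below are supported in $\Pi_0$, and we regard them as functions on $\Sigma$. Set
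\[
F:=\sum_{D\in\mathcal D}w_DP_{\abs D}^{[p_D]}.
\]
For small $\tau$ the collars of the circles $\partial D$ are pairwise disjoint. Then $\abs{F-S}\leq\delta$. Moreover the summands of $F$ Poisson commute, since their differentials have disjoint supports.

Following Sikorav, we introduce the partial sums
\[
R_i:=\sum_{D\subset U_i}w_DP_{\abs D},\qquad G_i:=R_i+\dots+R_m,\qquad G:=\sum_{i=2}^mG_i^{[q_i]}.
\]
Because the $a_i$ are non-increasing, $G_i$ is supported in $E_{a_i}$. The function $G_1^{[q_1]}$ is the radial Hamiltonian $H_{r_\tau}$ for the embedding $e$. From $G_i=R_i+G_{i+1}$, with $G_{m+1}=0$, we obtain
\begin{equation}\label{eq:telescope}
\sum_{i=1}^mR_i^{[q_i]}+\sum_{i=2}^mG_i^{[q_{i-1}]}=H_{r_\tau}+G.
\end{equation}
Every term here is a linear combination of the functions $P_\beta^{[q_i]}$ with $\beta\leq a_i$. These functions Poisson commute: for equal $i$ they are functions of the same radial coordinate on $U_i$, and for different $i$ they have disjoint supports.

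\medskip
\noindent\textbf{Step 3}: the estimate.

\smallskip
\noindent Fix $t$. For $D\subset U_i$, let $f_D$ be the time-$t$ map of $w_DP_{\abs D}^{[q_i]}$ and put $s_D:=p_D-q_i\in[0,a_1]$. Then $\theta^{s_D}f_D\theta^{-s_D}$ is the time-$t$ map of $w_DP_{\abs D}^{[p_D]}$.

For $i\geq2$, let $g_i$ be the time-$t$ map of $G_i^{[q_{i-1}]}$ and put $d_i:=q_i-q_{i-1}=a_{i-1}+\varepsilon$. Then $\theta^{d_i}g_i\theta^{-d_i}$ is the time-$t$ map of $G_i^{[q_i]}$.

List the discs of $\mathcal D$ in order of non-decreasing $s_D$. The commutation relations of Step 2 and \eqref{eq:telescope} give
\begin{align*}
\prod_D\bigl(\theta^{s_D}f_D\theta^{-s_D}\bigr)\ \prod_{i=2}^m\bigl(\theta^{d_i}g_i\theta^{-d_i}\bigr)&=\phi^t_F\,\phi^t_G,\\
\prod_Df_D\ \prod_{i=2}^mg_i&=\phi^t_{H_{r_\tau}}\phi^t_G.
\end{align*}
Note that we do not need $F$ and $G$ to commute. The exponents $s_D$ are non-decreasing, the exponents $d_2,\dots,d_m$ which follow them are non-increasing, and all lie in $[0,a_1+\varepsilon]$. By bi-invariance and Lemma \ref{lem:word},
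\[
d(\phi^t_F,\phi^t_{H_{r_\tau}})=d(\phi^t_F\phi^t_G,\phi^t_{H_{r_\tau}}\phi^t_G)\leq2(1+4\varepsilon)(a_1+\varepsilon)\leq2a'.\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\delta>0$, and take $h$ and $S$ from Lemma \ref{lem:approx} with $x_0=\lambda$. Apply Proposition \ref{prp:slide} to $S$, with $\tau$ so small that $r_\tau(x_j)=s_S(x_j)$ for $j=1,\dots,k$. The flows of $F$ and $H_{r_\tau}$ stay at bounded distance, so $\rho(F)=\rho(H_{r_\tau})$. Also $\abs{H-h-F}\leq2\delta$, so $\rho(H)\geq\rho(F)-4\delta$ by \eqref{eq:lip}. On the sphere all discs of $S$ have area less than $\frac12$, and hence $r_\tau(\frac12)=0$. Proposition \ref{prp:radial} now gives
\[
\rho(H)\geq\frac1{k+g}\abs[\Big]{\sum_{j=1}^ks_S(x_j)}-4\delta\geq\frac1{k+g}\abs[\Big]{\sum_{j=1}^ks_H(x_j)}-5\delta.
\]
Let $\delta\to0$.
\end{proof}

Since $\eta$ is allowed to vary, $\lambda$ ranges over a full interval, and these sums control the whole profile.

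\begin{cor}\label{cor:inversion}
For every $x>0$ there is a constant $M(x,g)$ such that $\sigma_H(x)\leq M(x,g)\rho(H)$ for all $H$ whose regular circles are contractible.
\end{cor}

\begin{proof}
Let $\lambda\geq x$ satisfy $s_H(\lambda)\neq0$. Then $\lambda<1$, and $\lambda<\frac12$ if $g=0$. The integer $k$ with $\frac1{k+1}\leq\lambda<\frac1k$ thus satisfies $k\geq1$, $k+2g\geq2$ and $k\leq1/x$.

If $k+2g\geq3$, then \eqref{eq:eta} gives $2\eta<\lambda/2$, so $x_j\geq3x/2$ for all $j\geq2$. Otherwise $g=0$ and $k=2$; then $x_2=1-\lambda>\frac12$ and $s_H(x_2)=0$. In both cases $\abs{s_H(x_j)}\leq\sigma_H(3x/2)$ for $j\geq2$. As $x_1=\lambda$, Theorem \ref{thm:lower} bounds $\abs{s_H(\lambda)}$ by $(k+g)\rho(H)+(k-1)\sigma_H(3x/2)$. Hence
\[
\sigma_H(x)\leq\Bigl(g+\frac1x\Bigr)\rho(H)+\frac1x\,\sigma_H\Bigl(\frac{3x}2\Bigr).
\]
Since $\sigma_H$ vanishes on $[1,\infty)$, finitely many iterations prove the claim.
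\end{proof}

\subsection{The upper bound}

\begin{prp}\label{prp:upper}
Assume that all regular circles of $H$ are contractible. Then for $0<x_0\leq\frac12$ and $t\geq0$,
\[
\norm{\phi^t_H}\leq\min\{1,2a(H)\}+t\bigl(2m_H(x_0)+4\sigma_H(x_0)\bigr).
\]
\end{prp}

\begin{proof}
Write $\sigma:=\sigma_H(x_0)$. Let $\delta>0$ and take $h$ and $S$ from Lemma \ref{lem:approx}, so that $\abs{s_S}\leq\sigma+\delta$ on $[x_0,\infty)$. Split $S=S_1+S_2+S_3$, where the three step functions collect the discs with area in $(0,x_0]$, in $(x_0,\frac12]$ and in $(\frac12,1)$ respectively.

\emph{Small discs.} Suppose that $p$ lies in a disc of $S_1$, and let $D$ be the largest such disc. Let $p'$ be a point outside $D$ and very close to $\partial D$. The discs of $S$ containing $p'$ are those which strictly contain $D$, and these are exactly the discs of $S_2$ and $S_3$ containing $p$. Thus $S_1(p)=S(p)-S(p')$. Letting $p'$ tend to $\partial D$ gives $\abs{S_1}\leq m_H(x_0)+2\delta$.

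\emph{Large discs.} No two discs of $S_3$ are disjoint, so they form a chain. Every value of $S_3$ is therefore of the form $s_S(x)$ with $x\geq\frac12$, and $\abs{S_3}\leq\sigma+\delta$.

\emph{The remaining discs.} We have $s_{S_2}(x)=s_S(y)-s_S(\frac12)$, where $y$ is the point of $[x_0,\frac12]$ closest to $x$. Hence $\osc s_{S_2}\leq2(\sigma+\delta)$. Apply Proposition \ref{prp:slide} to $S_2$, with $a=\min\{\frac12,a(H)\}$ and $a'=a+\delta$. For small $\tau$ we obtain $F$ with $\abs{F-S_2}\leq\delta$ and
\[
\norm{\phi^t_F}\leq2a'+t\osc r_\tau\leq2a+2\delta+2t(\sigma+\delta).
\]

Adding up the errors gives $\abs{H-h-F}\leq m_H(x_0)+\sigma+5\delta$. By \eqref{eq:lip},
\[
\norm{\phi^t_H}\leq2a+2\delta+t\bigl(2m_H(x_0)+4\sigma+12\delta\bigr).
\]
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case i) we have $\sigma_H\equiv0$. Fix $t\geq0$ and let $x_0\to0$ in Proposition \ref{prp:upper}. By Lemma \ref{lem:small} this gives $\norm{\phi^t_H}\leq\min\{1,2a(H)\}$.

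In case ii), suppose first that some regular circle is non-contractible. So are the nearby regular circles, and $H$ takes different values on them. One of these values differs from $\overline H$, and Lemma \ref{lem:essential} gives $\rho(H)>0$. If instead all regular circles are contractible, then $s_H(x)\neq0$ for some $x>0$, and $\rho(H)>0$ by Corollary \ref{cor:inversion}.
\end{proof}

\section{Optimality of the constant}\label{sec:sharp}

We use the following result of Lalonde and McDuff \cite{LM2} and of McDuff and Slimowitz \cite{McS}. Let $H$ be an autonomous Hamiltonian on a closed surface. Assume that neither its flow, nor the linearised flow at any critical point, has a non-constant closed orbit of period at most $1$. Then the path $(\phi^t_H)_{t\in[0,1]}$ minimises Hofer length in its homotopy class with fixed endpoints. In positive genus the Hamiltonian group is simply connected, so this means that $\norm{\phi^1_H}=\osc H$.

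\begin{proof}[Proof of Proposition \ref{prp:sharp}]
Choose $b<\frac12$ and a smooth non-increasing function $r$, constant near $0$ and vanishing on $[b,\infty)$, with $\abs{r'}<1$ and $2r(0)>1-\varepsilon$. Take two symplectic embeddings of $\D(b)$ with disjoint images. Let $H$ equal $H_r$ on the first image, $-H_r$ on the second, and $0$ elsewhere.

For each admissible $c\in(0,r(0))$, the levels $c$ and $-c$ are single circles, which enclose the same area and have opposite signs. Thus $s_H\equiv0$, and $\rho(H)=0$ by Theorem \ref{thm:main}.

The non-constant orbits of $H$ have period $1/\abs{r'}>1$. The Hessian of $H$ vanishes at every critical point, because $r$ is constant near $0$ and $r'\leq0$ forces $r''=0$ wherever $r'=0$. If $\Sigma$ is closed, the result quoted above gives $\norm{\phi^1_H}=2r(0)$. If $\Sigma$ is open, any Hamiltonian generating $\phi^1_H$ extends, together with $H$, to a closed surface of positive genus as in the proof of Proposition \ref{prp:radial}. Its length is therefore at least $2r(0)$. In both cases $\norm{\phi^1_H}>1-\varepsilon$.
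\end{proof}

\section{The dichotomy for continuous Hamiltonians}\label{sec:continuous}

Let $H$ be continuous and compactly supported. If smooth compactly supported functions $H_n$ converge uniformly to $H$, then \eqref{eq:lip} gives $\norm{\phi^t_{H_n}}\to\norm{\phi^t_H}$ for each $t$, and $\rho(H_n)\to\rho(H)$.

\begin{proof}[Proof of Theorem \ref{thm:continuous}]
Assume $\rho(H)=0$. Choose the $H_n$ with supports in a fixed compact set. If $\Sigma$ is closed, subtract constants so that $H$ and all the $H_n$ have mean zero. Put $\rho_n:=\rho(H_n)$, so that $\rho_n\to0$.

Choose smooth functions $\zeta_n:\R\to\R$ which vanish near $[-\rho_n,\rho_n]$ and converge uniformly to the identity. Then $H'_n:=\zeta_n\circ H_n$ also converges uniformly to $H$, with supports in the same compact set. Along a regular circle of $H'_n$ we have $\zeta_n'(H_n)\neq0$. So $H_n$ is constant on this circle, and the constant has absolute value greater than $\rho_n$. By Lemma \ref{lem:essential} the circle is contractible.

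Proposition \ref{prp:upper} and Corollary \ref{cor:inversion} therefore apply to $H'_n$. For $0<x_0\leq\frac12$ and $t\geq0$ they give
\[
\norm{\phi^t_{H'_n}}\leq1+t\bigl(2m_{H'_n}(x_0)+4M(x_0,g)\rho(H'_n)\bigr).
\]
Since $\rho(H'_n)\to0$, we obtain $\norm{\phi^t_H}\leq1+2t\sup_nm_{H'_n}(x_0)$. The sequence $(H'_n)$ converges uniformly, so it is equicontinuous, and by Lemma \ref{lem:small} the supremum tends to $0$ with $x_0$. Hence $\norm{\phi^t_H}\leq1=\Area(\Sigma)$.
\end{proof}

\end{document}
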